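\documentclass[10pt,a4paper]{article}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{latexsym}

\newtheorem{The}{Theorem}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newcommand{\pf}{\noindent\textit{Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title{Hilbert's fourteenth problem for \\ group schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We write down a linear action of the additive group on a
polynomial ring over~$\Z$ whose ring of invariants is not finitely
generated. Thus Weitzenb\"ock's theorem fails over the integers. The same
construction gives a converse to Seshadri's finiteness theorem: a smooth
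affine group scheme over~$\Z$ with connected fibers is reductive if and
only if all its linear representations over rings of algebraic integers
have finitely generated invariants.
\end{abstract}

\section{Introduction and statement of results}
Let $G$ be a flat affine group scheme of finite type over a Dedekind
domain~$A$. A \emph{representation} of~$G$ is a finitely generated
projective $A$-module~$U$ with a linear action of~$G$. We write $A[U]$ for
the symmetric algebra of the dual of~$U$. If $K$ is the fraction field
of~$A$, then the ring of invariants is
\[ A[U]^G=A[U]\cap K[U]^{G_K}. \]
Hilbert's fourteenth problem, in its form for linear actions, asks whether
this $A$-algebra is finitely generated. We are interested in the case
where $A$ is a \emph{number ring}, that is, the ring of integers of a
number field.

Over a field of characteristic zero the answer is yes for reductive
groups. It is also yes for the additive group~$\Ga$, by a theorem of
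Weitzenb\"ock~\cite{Wei,Ses1}. It is no in general, by Nagata~\cite{Nag}.
There are counterexamples for~$\Ga^3$, due to Mukai~\cite{Muk} over the
complex numbers and to Totaro~\cite{Tot} over all fields.

The theorem on reductive groups was extended to number rings by
Seshadri~\cite{Ses2}. Our first result is that Weitzenb\"ock's theorem has
no such extension. The derivation below belongs to the action of~$\Ga$ on
binary forms of degrees one, nine and four. Only the choice of lattice at
the prime two is unusual.

\begin{The}\label{explicit}
The kernel of the derivation
\begin{gather*}
2w_1\frac{\partial}{\partial w_0}+u_1\frac{\partial}{\partial u_0}
+\sum_{j=1}^{8}2(j+1)u_{j+1}\frac{\partial}{\partial u_j}\\
-v_0\frac{\partial}{\partial v_1}-8v_1\frac{\partial}{\partial v_2}
-6v_2\frac{\partial}{\partial v_3}-4v_3\frac{\partial}{\partial v_4}
\end{gather*}
of $\Z[w_0,w_1,u_0,\dots,u_9,v_0,\dots,v_4]$ is the ring of invariants of
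a representation of~$\Ga$ of rank~$17$ over~$\Z$. It is not a finitely
generated $\Z$-algebra.
\end{The}

The closest earlier example that I know is that of Daigle and
Freudenburg~\cite{DF}. Their derivation
$x^3\partial_s+s\partial_t+t\partial_u+x^2\partial_v$ is affine-linear
over the Dedekind domain $\Q[x]$, and its kernel is not finitely
generated. However, examples of that kind depend on the characteristic
being zero. Their analogues in characteristic~$p$ have finitely generated
invariants, by Kurano~\cite{Kur} and by Dufresne and
Maurischat~\cite{DM}. Our construction instead requires a residue field of
positive characteristic, since it uses the additivity of the Frobenius
map.

Recall that a smooth affine group scheme is \emph{reductive} if all its
geometric fibers are connected and reductive. The next theorem shows that,
among smooth affine groups with connected fibers, Seshadri's theorem is
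best possible.

\begin{The}\label{converse}
Let $G$ be a smooth affine group scheme with connected fibers over a
number ring~$A$. The following are equivalent.

$i)$ $G$ is reductive.

$ii)$ For every number ring $A'\supseteq A$ and every representation $U$
of~$G_{A'}$, the $A'$-algebra $A'[U]^G$ is finitely generated.
\end{The}

So one bad fiber suffices for a counterexample, even if the generic fiber
is a torus or is semisimple. Converses of this type are known when one
admits non-linear actions: see Popov~\cite{Pop} for actions on affine
varieties over a field, and the survey~\cite{vdK} for actions on algebras
over a general base. For linear actions the corresponding statement over a
field is false, because of Weitzenb\"ock's theorem.

Our proof of theorem~\ref{converse} uses a ramified extension of~$A$, and
I do not know if this can always be avoided. It can be avoided when the
generic fiber is itself bad.

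\begin{The}\label{nobasechange}
$i)$ Let $G$ be a flat affine group scheme of finite type over a number
ring~$A$, and suppose that its generic fiber has a non-trivial unipotent
radical. For every maximal ideal $\mathfrak p$ of~$A$ there is a
representation $U$ of~$G$ over~$A$ such that $A[U]^G$ is not finitely
generated, even after localisation at~$\mathfrak p$.

$ii)$ Over every discrete valuation ring of positive residue
characteristic, the group $\Ga$ has a representation whose ring of
invariants is not finitely generated.
\end{The}

All three theorems come from one local construction. We arrange that a
certain orbit meets the integral points of the representation in nine
separate pieces. An integral invariant is integral on each of them. After
removing a power of the uniformiser, its reduction is therefore a plane
curve with high multiplicity at nine points of the curve $y=x^q$, where
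$q$ is a power of the residue characteristic. We then show $i)$~that
finitely many invariants give a ratio of multiplicity to degree that is
bounded away from~$1/3$, once the cubic through the nine points is
discarded, and $ii)$~that there are invariants for which this ratio tends
to~$1/3$. This way of concluding is Nagata's~\cite{Nag}. Nine points on a
cubic were used for the same purpose by Steinberg~\cite{Ste}.

\section{Proof of theorem~\ref{explicit}}
In this section $R$ is a discrete valuation ring with uniformiser~$\pi$
and residue field~$k$ of characteristic $p>0$. We fix a power $q\geq4$
of~$p$. We prove the following proposition, and specialise it to
theorem~\ref{explicit} at the end of the section.

\begin{Pro}\label{main}
Let $G$ be a flat affine group scheme over~$R$, and let $E$ be a
representation with basis $e_0,\dots,e_n$, where $n\geq1$. Assume the
following.

$i)$ The special fiber $G_k$ preserves the subspaces
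$\langle e_0\rangle$ and $\langle e_1,\dots,e_n\rangle$ of $E/\pi E$.

$ii)$ There is a discrete valuation ring $R'\supseteq R$ with
uniformiser~$\pi$ and fraction field~$K'$, and there are
$\tau_1,\dots,\tau_9\in R'$ and $g_1,\dots,g_9\in G(K')$ with these
properties. The residues of the $\tau_i$ are algebraically independent
over~$k$, the matrix of $g_i$ on~$E$ has entries in~$R'$, and
\[ g_ie_0\equiv e_0+\tau_ie_1,\qquad g_ie_j\equiv e_j\quad(j\geq1)
\pmod\pi. \]

Then $G$ has a representation $U$ such that $R[U]^G$ is not finitely
generated.
\end{Pro}

Note that $i)$ prevents the $g_i$ from lying in $G(R')$, although their
matrices are integral.

\subsection{Nine points on the curve $y=x^q$}
Let $\kappa=k(t_1,\dots,t_9)$ be a rational function field. In the
projective plane with coordinates $(z:x:y)$ we consider the points
$P_i=(1:t_i:t_i^q)$. For $m\geq0$ let $\LL(d,m)$ be the space of forms of
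degree~$d$ over~$\kappa$ that have multiplicity at least~$m$ at
each~$P_i$.

\begin{Lem}\label{ninepoints}
$i)$ $\LL(d,m)=0$ if $d<3m$.

$ii)$ There is an irreducible cubic form $c$ such that
$\LL(3m,m)=\kappa c^m$ for all~$m$.

$iii)$ $\dim\LL(3m+1,m)=3m+3$.
\end{Lem}
\pf The space $\LL(d,m)$ is defined by $9\binom{m+1}2$ linear equations in
$\binom{d+2}2$ unknowns. So its dimension is at least~$1$ for $d=3m$, and
at least $3m+3$ for $d=3m+1$. The coefficients of the equations lie in
$k[t_1,\dots,t_9]$. It therefore suffices to prove the upper bounds for
one specialisation of the~$t_i$.

We work over an algebraic closure of $k(\xi,\eta)$, where $\xi,\eta$ are
indeterminates. Let $\Lambda_1$ be the line $y=x$. Let $\Lambda_2$ and
$\Lambda_3$ be the lines through $(\xi,\xi)$ and $(\eta,\eta)$,
respectively, with a common slope different from $0$ and~$1$. The three
lines form a triangle~$C$. Each side meets $y=x^q$ in $q$ distinct affine
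points, and none of these is a vertex. Choose three of them on each side.
They define a line bundle
\[ N=\mathcal O_C(3)\bigl(-\textstyle\sum P_i\bigr), \]
which has degree zero on each side.

We can make the choice so that $N$ has infinite order. Indeed, the
available points on~$\Lambda_1$ are those with $x\in\mathbf F_q$. Take
distinct $\alpha,\beta\in\mathbf F_q\setminus\{0,1\}$ and compare the
choices $\{0,\alpha,\beta\}$ and $\{1,\alpha,\beta\}$, keeping the other
six points fixed. Suppose that both gave a bundle of finite order. Then
for some $r>0$ the function $(x/(x-1))^r$ on $\Lambda_1$ would extend
to~$C$ as a constant on $\Lambda_2\cup\Lambda_3$. This is impossible,
since it takes different values at $\xi$ and~$\eta$.

Now blow up the nine points. For $m\geq1$, restriction to the strict
transform of~$C$ gives, for the specialised spaces,
\[ \dim\LL(d,m)\leq\dim\LL(d-3,m-1)+h^0\bigl(C,N^{m}(d-3m)\bigr). \]
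The last term vanishes for $d<3m$. It also vanishes for $d=3m$, since a
non-zero section of $N^m$ would have no zeros. For $d=3m+1$ it is at most
three, since a section that vanishes at the three vertices is zero. The
upper bounds follow by induction on~$m$.

It remains to see that the cubic $c$ spanning $\LL(3,1)$ is irreducible.
Otherwise three of the $P_i$ would lie on a line, or six on a conic. But
the monomials $1,t,t^2,t^q,t^{q+1},t^{2q}$ are distinct, so the relevant
determinants are non-zero polynomials in the~$t_i$.
\qed

We next lift some of these forms to~$R$ and make them symmetric in the
nine points.

\begin{Lem}\label{forms}
Let $m\geq1$, and put $M=9!\,m$ and $D=9!\,(3m+1)$. There is a polynomial
$\Phi_m\in R[a_0,\dots,a_9][z,x,y]$, homogeneous in the $a_j$ and
homogeneous of degree~$D$ in $z,x,y$, with the following properties. After
the substitution $\sum a_jT^j=\prod(T-t_i)$,

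$i)$ it lies in the ideal $(x-t_iz,\,y-t_i^qz)^M$ of
$R[t_1,\dots,t_9][z,x,y]$ for each~$i$;

$ii)$ its reduction modulo~$\pi$ is not divisible by~$c$ in
$\kappa[z,x,y]$.
\end{Lem}
\pf Permuting the $t_i$ changes $c$ only by a scalar. So if $c$ were
singular at one $P_i$, it would be singular at all of them, contradicting
$\LL(3,2)=0$. Hence the multiples of~$c$ in $\LL(3m+1,m)$ form the
subspace $c\,\LL(3m-2,m-1)$, which has dimension~$3m$.

Over the discrete valuation ring $R[t_1,\dots,t_9]_{(\pi)}$, consider the
forms of degree $3m+1$ that lie in all nine ideals
$(x-t_iz,\,y-t_i^qz)^m$. They make up the kernel of a map between free
modules. This kernel is a direct summand, and its rank is at least $3m+3$
by the count made above. It therefore contains a form~$\varphi$ whose
reduction is not divisible by~$c$. Multiplying by a unit, we may assume
that $\varphi$ has coefficients in $R[t_1,\dots,t_9]$.

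Take the product of the $9!$ forms obtained from $\varphi$ by permuting
the~$t_i$. It satisfies $i)$. It satisfies $ii)$ because $c$ is
irreducible and symmetric up to scalars. Being symmetric in the~$t_i$, it
is a polynomial in $a_0,\dots,a_8$ and $z,x,y$. We obtain $\Phi_m$ by
homogenising with~$a_9$.
\qed

\subsection{The representation and some of its invariants}
We now begin the proof of proposition~\ref{main}. Let $X_0,\dots,X_n$ be
the basis of $E^\vee$ dual to the~$e_j$, and put
\[ U_0=(E^\vee)^{n+1}\oplus S^9E^\vee\oplus(S^qE^\vee)^\vee\oplus\det E. \]
We write its elements as $(\ell_0,\dots,\ell_n;h;v;\delta)$. Thus the
$\ell_j$ are linear forms, $h$ is a form of degree nine, and $v$ is a
linear functional on the forms of degree~$q$. Let $U\subseteq U_0$ be the
lattice defined by the following congruences modulo~$\pi$:
\begin{equation}\label{congruences}
\begin{gathered}
\ell_0(e_j)\equiv0\quad(j\geq1),\qquad
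\ell_j(e_0)\equiv0\quad(j\geq2),\qquad h(e_0)\equiv0,\\
v(X_0^{q-1}X_j)\equiv v(X_j^q)\equiv0\quad(j\geq1).
\end{gathered}
\end{equation}

By assumption, $G_k$ preserves the line spanned by $X_0$ and the span of
$X_1,\dots,X_n$. As $k$ has characteristic~$p$, it also preserves the span
of $X_1^q,\dots,X_n^q$. So the conditions~(\ref{congruences}) define a
$G_k$-submodule of $U_0/\pi U_0$, and $U$ is a representation of~$G$.

Each congruence says that one of the standard coordinates on~$U_0$ is
divisible by~$\pi$. Hence for any $R$-algebra~$S$ without $\pi$-torsion,
$U\otimes S$ consists of the elements of $U_0\otimes S$ that
satisfy~(\ref{congruences}) modulo~$\pi S$. The $v$-part of~$U$ is a
direct summand as a representation. We grade $B=R[U]^G$ by the degree
in~$v$.

Put $\Delta=\langle\delta,\ell_0\wedge\dots\wedge\ell_n\rangle$. Where
$\Delta\neq0$, let $f_0,\dots,f_n$ be the basis dual to
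$\ell_0,\dots,\ell_n$. By Cramer's rule the vectors $\Delta f_j$ are
polynomial in $\ell$ and~$\delta$, with coefficients in~$R$. So the
formulas
\begin{gather*}
a(T)=\sum a_jT^j=h(\Delta f_0+T\Delta f_1),\\
z=v(\ell_0^q),\qquad x=v(\ell_0^{q-1}\ell_1),\qquad y=v(\ell_1^q)
\end{gather*}
define elements $a_j,z,x,y$ of $R[U_0]\subseteq R[U]$. They are invariant
under all of $\GL(E)$. With $M$ and $D$ as in lemma~\ref{forms}, put
\[ F_m=\pi^{-M}\Phi_m(a_0,\dots,a_9;z,x,y). \]

\begin{Lem}\label{integral}
$F_m$ is an element of $B$, of degree~$D$.
\end{Lem}
\pf Only the integrality needs proof. It can be checked in the strict
henselisation $S$ of $R[U]_{(\pi)}$, which is a discrete valuation ring
with uniformiser~$\pi$.

The elements $\ell_0(e_0)$, $\Delta$, $a_9$ and the discriminant of $a(T)$
are units in~$S$. To see this, evaluate them at a $\bar k$-point of~$U$
whose image in $U_0\otimes\bar k$ has $\ell_j=X_j$,
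$\delta=e_0\wedge\dots\wedge e_n$ and $h=\prod(X_1-c_iX_0)$, where
$c_1=0,c_2,\dots,c_9$ are distinct. Consequently
$a(T)=a_9\prod(T-t_i)$ with $t_i\in S$.

Put $\tau=\ell_1(e_0)/\ell_0(e_0)$. By~(\ref{congruences}) we have
\[ e_0=\sum_j\ell_j(e_0)f_j\equiv\ell_0(e_0)(f_0+\tau f_1)\pmod\pi. \]
Since $h(e_0)\equiv0$, this gives $a(\tau)\equiv0$. So we may assume that
$\tau\equiv t_1$.

The form $\lambda=\ell_1-\tau\ell_0$ is a linear combination of
$X_1,\dots,X_n$, and $\ell_0$ is congruent to a multiple of~$X_0$. The
conditions on~$v$ in~(\ref{congruences}) therefore give
\[ x-\tau z=v(\ell_0^{q-1}\lambda)\equiv0,\qquad
y-\tau^qz\equiv v(\lambda^q)\equiv0. \]
Thus $\pi$ divides $x-t_1z$ and $y-t_1^qz$. By lemma~\ref{forms}~$i)$ and
the homogeneity in the~$a_j$, it follows that $\pi^M$ divides~$\Phi_m$.
\qed

\subsection{A bound for all invariants}
From now on $z,x,y$ are again independent variables. Define a point
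$u\in U_0\otimes R'[z,x,y]$ by
\begin{gather*}
\ell_j=X_j,\qquad h=\prod_{i=1}^9(X_1-\tau_iX_0),\qquad
\delta=e_0\wedge\dots\wedge e_n,\\
v(X_0^q)=z,\qquad v(X_0^{q-1}X_1)=x,\qquad v(X_1^q)=y,
\end{gather*}
with $v$ zero on all other monomials. Evaluation at~$u$ is a graded
homomorphism $B\rightarrow K'[z,x,y]$.

The point $u$ is not integral for the lattice~$U$. We claim, however, that
\[ g_i^{-1}u\in U\otimes S_i,\qquad\text{where}\qquad
S_i=R'\Bigl[z,\frac{x-\tau_iz}{\pi},\frac{y-\tau_i^qz}{\pi}\Bigr]. \]
Indeed, $g_i^{-1}u$ has the components $\ell_j\circ g_i$, $h\circ g_i$ and
$\varphi\mapsto v(\varphi\circ g_i^{-1})$. The first line
of~(\ref{congruences}) holds because $g_ie_0\equiv e_0+\tau_ie_1$ and
$g_ie_j\equiv e_j$. Modulo~$\pi$, composition with $g_i^{-1}$ sends $X_1$
to $X_1-\tau_iX_0$ and fixes the other~$X_j$. So the quantities in the
second line are congruent to $x-\tau_iz$ and $y-\tau_i^qz$ for $j=1$, and
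to zero for $j\geq2$. This proves the claim.

Let $F\in B$ be homogeneous of degree~$d$, with $F(u)\neq0$. Write
$F(u)=\pi^{-r}\psi$, where $\psi\in R'[z,x,y]$ is not divisible by~$\pi$.
For each~$i$ we have
\[ F(u)=F(g_i^{-1}u)\in S_i. \]
Expand $\psi$ in the variables $z$, $x-\tau_iz$ and $y-\tau_i^qz$. We see
that the terms of degree less than~$r$ in the last two variables have
coefficients divisible by~$\pi$. We embed $\kappa$ in the residue field
of~$R'$ by sending $t_i$ to the residue of~$\tau_i$. Then the reduction
of~$\psi$ has multiplicity at least~$r$ at every~$P_i$. By
lemma~\ref{ninepoints}, which is unaffected by a field extension, we get
$3r\leq d$. Moreover, if $3r=d>0$ then the reduction of $\psi$ is a scalar
multiple of~$c^r$.

Choose a cubic form $\tilde c$ over $R'$ that lifts~$c$, and put
$\bar S=R'[z,x,y]/(\tilde c)$. This ring has no $\pi$-torsion. Let
\[ \rho\colon B\rightarrow\bar S[1/\pi] \]
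be evaluation at~$u$ followed by reduction modulo~$\tilde c$. In the case
$3r=d>0$ the image of~$\psi$ in $\bar S$ is divisible by~$\pi$. So we have
shown the following for every homogeneous $F\in B$. If $d=0$, then
$\rho(F)\in\bar S$. If $d>0$, then $\rho(F)\in\pi^{-r'}\bar S$ for an
integer $r'\geq0$ with $3r'<d$.

Suppose now that $B$ is finitely generated. Then it has finitely many
homogeneous generators. Hence there is a number $\theta<1/3$ such that
\[ \rho(B_d)\subseteq\pi^{-\lfloor\theta d\rfloor}\bar S
\qquad\text{for all }d. \]
On the other hand, at the point~$u$ we have $\Delta=1$ and
$a(T)=\prod(T-\tau_i)$, and the invariants $z,x,y$ take the values
$z,x,y$. By lemma~\ref{forms}~$ii)$, the element $\pi^M\rho(F_m)$
of~$\bar S$ is not divisible by~$\pi$. Lemma~\ref{integral} now gives
$M\leq\theta D$, that is,
\[ \frac m{3m+1}\leq\theta\qquad\text{for all }m\geq1. \]
This is a contradiction, and proposition~\ref{main} is proved.
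\qed

\subsection{The seventeen variables}
Take $R=\Z_{(2)}$, $\pi=2$, $q=4$ and $n=1$. Let $t\in\Ga$ act by
$e_0\mapsto e_0-2te_1$ and $e_1\mapsto e_1$. The hypotheses of
proposition~\ref{main} hold with $R'=R[\tau_1,\dots,\tau_9]_{(2)}$ and
with $g_i$ the point $t=-\tau_i/2$.

The group fixes $X_0$ and $e_0\wedge e_1$. So the equations $\ell_0=X_0$
and $\delta=e_0\wedge e_1$ cut out an invariant affine subspace $U'$
of~$U$, which is itself a representation with coordinates
$(\ell_1,h,v)$. The points $u$ and $g_i^{-1}u$ satisfy these equations,
and the $F_m$ restrict to integral invariants on~$U'$. The proof above
therefore applies to~$U'$ without change, and $R[U']^{\Ga}$ is not
finitely generated.

By~(\ref{congruences}) we obtain coordinates on $U'$ by writing
\[ \ell_1=w_0X_0+w_1X_1,\qquad
h=2u_0X_0^9+\sum_{j=1}^9u_jX_0^{9-j}X_1^j, \]
and by denoting the values of $v$ on $X_0^4,X_0^3X_1,\dots,X_1^4$ by
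$v_0,2v_1,v_2,v_3,2v_4$. The element $t$ acts on $\ell_1$ and~$h$ by the
substitution $X_1\mapsto X_1+2tX_0$. It acts on~$v$ by composition with
the inverse substitution. This action is defined over~$\Z$, and its
derivative at $t=0$ is the derivation in theorem~\ref{explicit}. As we are
in characteristic zero, the kernel of the derivation is the ring of
invariants. Its localisation at~$2$ is $R[U']^{\Ga}$, so the theorem
follows.

\section{Proof of theorem~\ref{converse}}
Seshadri's theorem \cite[Theorem~2]{Ses2} says that a reductive group
scheme acting linearly on an affine space over a ring of finite type
over~$\Z$ has finitely generated invariants. Finite generation can be
checked locally on the base, so this gives $i)\Rightarrow ii)$.

For the converse we may work at a single prime. Indeed, every finite
subset of a comodule for a flat affine group scheme over a Dedekind domain
lies in a finitely generated subcomodule~\cite[1.5]{Ser}. It follows that
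every representation of the generic fiber contains a stable lattice. It
also follows that every representation over a localisation
$A_{\mathfrak p}$ is the localisation of a representation over~$A$.
Finally, taking invariants commutes with localisation.

Suppose that $G$ is not reductive. The points of the base with reductive
fiber form an open set \cite[XIX~2.6]{SGA3}, so some closed fiber $G_k$ is
not reductive. Let $R$ be the corresponding local ring of~$A$. To
\emph{extend}~$R$ will mean to replace it by a local ring of a larger
number ring that dominates it. The letters $\pi$, $k$ and~$K$ always refer
to the current ring. We must show that the hypotheses of
proposition~\ref{main} can be satisfied after extending~$R$. Let $d$ be
the relative dimension of~$G$.

\subsection{A lattice on which the special fiber has a large kernel}
Let $L$ be a stable lattice in a faithful representation of~$G_K$. Choose
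a composition series of the $G_k$-module $L/\pi L$, say of length~$r$. As
$k$ is perfect, the unipotent radical of~$G_k$ is defined over~$k$. It has
positive dimension, and it acts trivially on the composition factors.

Choose a basis $b_j$ of~$L$ adapted to the series, and let
$\nu(j)\in\{0,\dots,r-1\}$ be the step at which $b_j$ first appears. The
matrix coefficients $m_{ij}\in R[G]$ are then divisible by~$\pi$ whenever
$\nu(i)>\nu(j)$. We extend~$R$ by an element $\varpi$ with $\varpi^r=\pi$,
and make the standard change to the lattice with basis
$\varpi^{\nu(j)}b_j$. The new coefficients $\varpi^{\nu(j)-\nu(i)}m_{ij}$
are integral. They are divisible by $\varpi$ whenever $\nu(i)\neq\nu(j)$.
So the reduction of the new lattice is the direct sum of the composition
factors.

We may therefore assume that the image $H$ of $G_k$ in $\GL(L/\pi L)$ has
dimension less than~$d$.

We now apply Chevalley's construction to~$H$. Let $V$ be the module of
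polynomials over~$R$ of bounded degree in the matrix entries, with
$\GL(L)$ acting by right translation. Let $J\subseteq V/\pi V$ be the
subspace of polynomials vanishing on~$H$. If the bound on the degree is
large, then $J$ generates the ideal of~$H$, and the stabiliser of~$J$
is~$H$. Put $E=\bigwedge^{\dim J}V$, and let $e_0\in E$ lift a generator
of $\bigwedge^{\dim J}J$. Then $E$ is a representation of $\GL(L)$, and
hence of~$G$. The stabiliser in $\GL(L/\pi L)$ of the line
$\langle e_0\rangle\subseteq E/\pi E$ is~$H$. In particular $G_k$
preserves this line.

\subsection{An arc that moves the line}
Let $\bar G$ be the schematic closure of $G_K$ in $\GL(L)$. It is a flat
subgroup scheme, and its special fiber has pure dimension~$d$. Let $Y$ be
an irreducible component of $\bar G_{\bar k}$ through the identity. It is
not contained in~$H$, so the map $g\mapsto\langle ge_0\rangle$ is not
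constant on~$Y$.

The scheme $\bar G$ need not be smooth, so we use the reduced fiber
theorem (\cite{BLR}, \cite[Tag~09IL]{Stacks}). For a flat $R$-scheme of
finite type with smooth generic fiber, it says that after extending~$R$
the normalisation is smooth over~$R$ on a dense subset of the special
fiber. The normalisation map is finite and surjective. Hence some
component $Y'$ of the geometric special fiber of the normalisation
of~$\bar G$ maps onto~$Y$.

Let $\breve R$ be the completion of the maximal unramified extension
of~$R$. At a general $\bar k$-point of~$Y'$, the completed local ring of
the normalisation over $\breve R$ is $\breve R[[s_1,\dots,s_d]]$.
Modulo~$\pi$, the map $g\mapsto\langle ge_0\rangle$ is not constant on
this formal neighbourhood. It remains non-constant after a suitable
substitution $s_j=s^{n_j}$ with all $n_j\geq1$. We obtain a point
$\gamma_0(s)\in\bar G(\breve R[[s]])$, and we put
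$\gamma(s)=\gamma_0(0)^{-1}\gamma_0(s)$.

Then $\gamma(0)=1$, and $\gamma(s)e_0$ is not a multiple of $e_0$
modulo~$\pi$. Complete $e_0$ to a basis $e_0,\dots,e_n$ of~$E$. We can
write
\begin{equation}\label{arc}
\gamma(s)e_0\equiv\alpha(s)e_0+s^{b}w(s)\pmod\pi,
\end{equation}
where $b\geq1$ and $w(s)$ is a combination of $e_1,\dots,e_n$ with
$w(0)\neq0$. After an unramified extension of~$R$ and a linear change of
$e_1,\dots,e_n$, we may assume that $w(0)=e_1$.

\subsection{Rescaling}
Extend $R$ once more, by an element $\varpi$ with $\varpi^{b+1}=\pi$. Let
$E'$ be the lattice with basis
\[ e_0'=e_0,\qquad e_j'=\varpi^be_j\quad(j\geq1). \]
In passing from $E$ to $E'$, the matrix entries $m_{j0}$ with $j\geq1$ are
multiplied by $\varpi^{-b}$. The entries $m_{0j}$ with $j\geq1$ are
multiplied by~$\varpi^b$, and the others do not change.

For the action of~$G$ on~$E$, the entries $m_{j0}$ with $j\geq1$ are
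divisible by~$\pi$. So $E'$ is a representation of~$G$, and both
off-diagonal blocks vanish modulo~$\varpi$. This is hypothesis~$i)$ of
proposition~\ref{main}.

For hypothesis~$ii)$, let $R'$ be the completion of
$\breve R[\varpi][\sigma_1,\dots,\sigma_9]_{(\varpi)}$, where the
$\sigma_i$ are indeterminates. Put
\[ g_i=\gamma(\varpi\sigma_i)\in\bar G(R')\subseteq G(K'). \]
On $E$, the matrix of $g_i$ is congruent to the identity modulo~$\varpi$.
By~(\ref{arc}), its entries satisfy
\[ m_{10}\equiv\varpi^b\sigma_i^b,\qquad m_{j0}\equiv0\quad(j\geq2)
\pmod{\varpi^{b+1}}. \]
Hence its matrix on $E'$ is integral, and
\[ g_ie_0'\equiv e_0'+\sigma_i^be_1',\qquad
g_ie_j'\equiv e_j'\quad(j\geq1)\pmod\varpi. \]
The elements $\tau_i=\sigma_i^b$ have algebraically independent residues.
So proposition~\ref{main} applies to $E'$ over $R[\varpi]$, and
theorem~\ref{converse} is proved.

\section{Proof of theorem~\ref{nobasechange}}
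For part~$ii)$, let $t\in\Ga$ act on $R^2$ by $e_0\mapsto e_0+\pi te_1$
and $e_1\mapsto e_1$. Proposition~\ref{main} applies with
$R'=R[\tau_1,\dots,\tau_9]_{(\pi)}$ and with $g_i$ the point
$t=\tau_i/\pi$.

For part~$i)$ it suffices, as in the previous section, to verify the
hypotheses of the proposition over $R=A_{\mathfrak p}$. Let $N$ be the
unipotent radical of~$G_K$. Since $K$ has characteristic zero, $G_K$ is
the semidirect product of~$N$ and a subgroup~\cite{Mos}. So $G_K$ acts by
affine transformations on the non-zero vector space $W=N/[N,N]$, with $N$
acting through all the translations. This gives an extension of
representations
\[ 0\rightarrow W\rightarrow E_K\rightarrow K\rightarrow0 \]
with trivial quotient.

Choose a stable lattice $L\subseteq E_K$ and an element $e_0\in L$ that
generates $L/(L\cap W)$. Put
\[ E=Re_0\oplus\pi^{-1}(L\cap W), \]
and let $e_1,\dots,e_n$ be a basis of the second summand. The group $G$
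preserves that summand, and it moves $e_0$ only by elements of
$L\cap W\subseteq\pi E$. So $E$ is a representation satisfying
hypothesis~$i)$.

Take $R'=R[\tau_1,\dots,\tau_9]_{(\pi)}$. The map
$N(K')\rightarrow W\otimes K'$ is surjective, since the characteristic is
zero. Hence there are $g_i\in N(K')$ that fix~$W$ and send $e_0$ to
$e_0+\tau_ie_1$. This is hypothesis~$ii)$, and the proof is complete.

\end{document}
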